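\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\sC}{\mathsf{C}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fr}{\mathfrak{r}}
\DeclareMathOperator{\at}{at}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\ed}{ed}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\fl}{\mathsf{fl}}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lin}{Lin}
\DeclareMathOperator{\md}{\mathsf{mod}}
\DeclareMathOperator{\per}{\mathsf{per}}
\DeclareMathOperator{\Pure}{Pure}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tor}{Tor}

\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}[Lemma]{Theorem}
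\newtheorem{Corollary}[Lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Lemma]{Definition}
\newtheorem{Setup}[Lemma]{Setup}
\newtheorem{Construction}[Lemma]{Construction}
\newtheorem{Remark}[Lemma]{Remark}

\begin{document}
\setlength{\parindent}{0pt}
\setlength{\parskip}{7pt}

\title{Auslander-Reiten triangles in tame subcategories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Tameness alone forces a subcategory to have Auslander-Reiten triangles. Let $\sC$ be a tame subcategory, closed under extensions and summands, of a Hom-finite algebraic triangulated category with a generator. Over an uncountable algebraically closed field, all but countably many indecomposable objects $X$ of $\sC$ have an Auslander-Reiten triangle
\[
  X \longrightarrow U \longrightarrow X \longrightarrow \Sigma X
\]
in $\sC$, and they lie in homogeneous tubes. Neither covers nor Auslander-Reiten triangles in the ambient category are assumed.

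In characteristic zero the connecting morphism is the Atiyah class of a derivation of the ground field, and this characterizes the subcategories whose indecomposables depend on at most one parameter. As an application, Crawley-Boevey's theorem that $\tau X \cong X$ for almost all modules over a tame algebra is extended to tame contravariantly finite resolving subcategories over arbitrary finite dimensional algebras.
\end{abstract}

\maketitle

\section{Introduction}

The usual way to obtain Auslander-Reiten sequences in a subcategory is to approximate those of the ambient category. This goes back to Auslander and Smal\o\ \cite{AS} and was refined by Kleiner \cite{Kleiner}. J\o rgensen \cite{J} introduced Auslander-Reiten triangles in a subcategory $\sC$ of a triangulated category $\sT$. He proved that if $X$ in $\sC$ is not Ext-projective and has a translate $\tau X$ in $\sT$, then $X$ ends an Auslander-Reiten triangle in $\sC$ precisely when $\tau X$ has a $\sC$-cover. To use this criterion one must still find the cover.

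For the full module category of a tame algebra, the translate is almost always known in advance. Crawley-Boevey \cite[thm.\ D and cor.\ E]{CB1} proved that in each dimension, all but finitely many indecomposable modules satisfy $\tau X \cong X$ and lie in homogeneous tubes. For the converse, see the recent paper \cite{CCWX}. Bautista \cite{Bautista} obtained an analogue for derived tame algebras. The proofs in \cite{CB1} and \cite{Bautista} translate the category into a matrix problem and apply the reduction algorithm for bocses. A general subcategory comes with no such translation.

We prove a version of Crawley-Boevey's theorem for all tame subcategories closed under extensions and summands. In this generality it is first of all an existence theorem.

\begin{itemize}
\item Over an uncountable field, all but countably many indecomposables of a tame subcategory $\sC$ lie in homogeneous tubes of $\sC$ (Theorem \ref{thm:countable}). In particular, the covers in J\o rgensen's criterion exist for these objects and have the form $X \to \tau X$.

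\item Over any algebraically closed field, a bounded collection of Auslander-Reiten triangles in a tame subcategory has isomorphic end terms, with finitely many exceptions (Theorem \ref{thm:finite}). This applies to tame torsion classes and tame contravariantly finite resolving subcategories, also over wild algebras (Corollary \ref{cor:modules}).
\end{itemize}

Both statements follow from Theorem \ref{thm:main}, which concerns fields of definition. In characteristic zero that theorem also gives a formula and a converse. Differentiating the structure constants of $X$ along a derivation of the ground field gives a morphism $X \to \Sigma X$, the Atiyah class. The indecomposables of $\sC$ depend on at most one parameter if and only if each of their non-zero Atiyah classes defines an Auslander-Reiten triangle in $\sC$.

The proof uses no bocses. An object over a function field is viewed as a large object over the field of constants, an idea taken from Crawley-Boevey's generic modules \cite{CB2}. Its endomorphism ring becomes artinian after maps through constant objects are factored out. We show that either the radical of this ring is invisible to $\sC$, which produces tubes, or it produces a second parameter by way of Birkhoff's family of submodules \cite{RS}. Fields of definition have been related to representation type by Benson and Reichstein \cite{BR} and by Scavia \cite{Scavia}.

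The remainder of this section fixes terminology. Section \ref{sec:lemmas} contains the lemmas, Section \ref{sec:main} the main theorem, and Section \ref{sec:tame} the applications to tame subcategories.

\begin{Setup}
\label{set:blanket}
The field $k$ is algebraically closed, $B$ is a dg $k$-algebra with $\dim_k \HH^i(B) < \infty$ for each $i$, and $\sT = \per B$ is its perfect derived category. We fix a full subcategory $\sC$ of $\sT$ closed under isomorphisms, extensions, and direct summands.
\end{Setup}

By \cite{Keller}, this covers every Hom-finite algebraic triangulated category with split idempotents and a classical generator. Examples are bounded derived categories of finite dimensional algebras and of projective schemes, stable categories of self-injective algebras, and Hom-finite cluster categories.

\begin{Definition}
Following \cite{J}, a distinguished triangle $A \to U \to X \xrightarrow{d} \Sigma A$ with $A$, $U$, $X$ in $\sC$ is an \emph{Auslander-Reiten triangle in $\sC$} if
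\begin{itemize}
\item[(a)] $d \neq 0$;
\item[(b)] $\Sigma(g)d = 0$ for each non-section $g : A \to A'$ in $\sC$;
\item[(c)] $dh = 0$ for each non-retraction $h : X' \to X$ in $\sC$.
\end{itemize}
We then call $d$ \emph{almost split in $\sC$}. A \emph{homogeneous tube of $\sC$} is a sequence $X^{(1)}, X^{(2)}, \ldots$ of pairwise non-isomorphic indecomposables with Auslander-Reiten triangles
\[
  X^{(m)} \to X^{(m-1)} \oplus X^{(m+1)} \to X^{(m)} \to \Sigma X^{(m)}
\]
in $\sC$, where $X^{(0)} = 0$.
\end{Definition}

\begin{Remark}
\label{rmk:AR}
The end terms of an Auslander-Reiten triangle have local endomorphism rings by \cite[lem.\ 2.4]{J}.

Suppose that $d$ satisfies (a) and (c), and let $d' : X \to \Sigma A'$ be non-zero with $A'$ in $\sC$. In the triangle of $d'$, the morphism to $X$ is a non-retraction in $\sC$, so $d = \Sigma(g')d'$ for some $g'$. This shows that an Auslander-Reiten triangle is determined by $X$ up to isomorphism.

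It also shows that (a) and (c) imply (b) when $\End(A)$ is local. Indeed, if $\Sigma(g)d \neq 0$ then $d = \Sigma(g'g)d$ for some $g'$, so $g'g$ is not nilpotent and is therefore invertible.
\end{Remark}

\begin{Definition}
\label{def:tame}
A class of objects of $\sT$ is \emph{bounded} if there are an object $S$ and an integer $N$ such that each member is a direct summand of an iterated extension of $N$ copies of $S$.

A \emph{one-parameter family} is an object $F$ of $\per(B \otimes_k R)$, where $R$ is a finitely generated commutative $k$-algebra of Krull dimension at most one. Its \emph{fibres} are the objects $F \otimes^{\mathrm{L}}_R k$ given by the $k$-algebra homomorphisms $R \to k$.

The subcategory $\sC$ is \emph{tame} if each bounded class of indecomposables of $\sC$ consists of direct summands of fibres of a single one-parameter family.
\end{Definition}

The ring $R$ may be a product, so finitely many curves are allowed, and they need not be rational. An algebra which is tame in the usual sense has a tame module category; see the discussion before Corollary \ref{cor:modules}.

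\section{Lemmas}
\label{sec:lemmas}

\begin{Setup}
\label{set:constants}
In this section and the next, $k_0 \subset k$ is an algebraically closed subfield over which $k$ has infinite transcendence degree, and $B = B_0 \otimes k$ for a dg $k_0$-algebra $B_0$. Unadorned tensor products are over $k_0$, all bimodules are $k_0$-central, and all derivations are $k_0$-linear. Spaces of linear maps are denoted by $\Lin$.

For a commutative $k_0$-algebra $R$, put $\sT_R = \per(B_0 \otimes R)$. Base change to $R$ is written $X \mapsto X_R$. For a field $K$, morphisms in the derived category of $B_0 \otimes K$ are called \emph{$K$-linear} and their spaces are written $\Hom_K$.

Let $\sD$ be the full derived category of $B_0$. An object $X$ of $\sT_K$ restricts to an object $|X|$ of $\sD$ on which $K$ acts. Hence $\Hom_{\sD}(X,Y) := \Hom_{\sD}(|X|,|Y|)$ is a $K$-bimodule for $X$ and $Y$ in $\sT_K$.

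An object of $\sT$ is \emph{defined over} an intermediate field $k_0 \subset K \subset k$ if it comes from $\sT_K$. It is \emph{constant} if it is defined over $k_0$. The \emph{essential dimension} $\ed X$ is the least transcendence degree over $k_0$ of a field over which $X$ is defined. A \emph{function field} is a finitely generated extension of $k_0$ of transcendence degree one.
\end{Setup}

Three standard facts will be used freely.

First, $\Hom_{K'}(X_{K'},Y_{K'}) = \Hom_K(X,Y) \otimes_K K'$ for a field extension $K \subset K'$. Each $\sT_K$ is a Hom-finite Krull-Schmidt category, and $X_{K'} \cong Y_{K'}$ implies $X \cong Y$ by the Noether-Deuring argument. If $\End_K(X)$ is local with residue field $K$, then $X_{K'}$ is indecomposable. In particular, the summands of an object defined over an algebraically closed field are defined over that field.

Second, $R \mapsto \sT_R$ commutes with filtered colimits; see \cite[lem.\ 2.10]{TV}. Thus objects and isomorphisms are defined over finitely generated subalgebras.

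Third, the tensor product of two function fields is a Dedekind domain whose proper quotients are finite dimensional over each of the two fields. In particular, the Hochschild cohomology $\HH^n(K,-) = \Ext^n_{K \otimes K}(K,-)$ of a function field vanishes for $n \geq 2$.

Call a morphism $X \to \Sigma Y$ in $\sT_K$, and its triangle, \emph{pure} if the morphism becomes zero in $\sD$. Write $\Pure(X,Y)$ for the space of these morphisms. Since $\Hom_k(S_k,X_k) = \Hom_{\sD}(S,|X|) \otimes_K k$ for $S$ in $\sT_{k_0}$, we have
\begin{equation}
\label{equ:pure}
  dh = 0 \quad \text{for } d \in \Pure(X,Y) \otimes_K k \text{ and } h : S_k \to X_k.
\end{equation}

\begin{Lemma}
\label{lem:pure}
Let $K$ be a function field and let $X$ and $Y$ be in $\sT_K$. The map $\Hom_K(X,Y) \to \HH^0(K,\Hom_{\sD}(X,Y))$ is surjective, and there is a natural isomorphism
\[
  \HH^1(K,\Hom_{\sD}(X,Y)) \cong \Pure(X,Y).
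\]
If $Y \to U \to X \to \Sigma Y$ is the pure triangle of a derivation $\delta$, then $|U| \cong |Y| \oplus |X|$, with $a \in K$ acting by $\left(\begin{smallmatrix} a & \delta(a) \\ 0 & a \end{smallmatrix}\right)$.
\end{Lemma}

\begin{proof}
Put $R = K \otimes K$ and $M = \Hom_{\sD}(X,Y)$. The kernel $I$ of the multiplication $R \to K$ is a finitely generated projective $R$-module. Adjunction gives $\Hom_K(X \otimes_K N,Y) = \Hom_R(N,M)$ for $N = R$, and hence for $N = I$. So the triangle $X \otimes_K I \to X \otimes_K R \to X \to$ gives an exact sequence
\[
  \Hom_K(X,Y) \to M \to \Der(K,M) \to \Pure(X,Y) \to 0,
\]
whose second map takes an element to its inner derivation. This proves the first two claims.

In $\sD$, the morphism $X \otimes_K R \to X$ has a canonical section whose commutator with $K$ is the universal derivation. The triangle of $\delta$ is the homotopy pushout along $\delta : X \otimes_K I \to Y$. So $|U| \to |X|$ has a section whose commutator with $a$ is $\delta(a)$.
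\end{proof}

Let $\fd$ be the ideal of morphisms in $\sD$ which factor through an object $S \otimes V$, with $S$ in $\sT_{k_0}$ and $V$ a $k_0$-vector space.

\begin{Lemma}
\label{lem:constant}
Let $K \subset k$ be a function field and let $X$ and $Y$ be in $\sT_K$.
\begin{itemize}
\item[(i)] As a $K \otimes K$-module, $\fd(X,Y)$ is injective and $\Hom_{\sD}(X,Y)/\fd(X,Y)$ has finite length.

\item[(ii)] If $|X|$ has a non-zero summand whose identity lies in $\fd$, then $X$ has a non-zero summand $S_K$ with $S$ in $\sT_{k_0}$.

\item[(iii)] Let $K' \subset k$ be a function field which is not contained in the algebraic closure of $K$, and let $X'$ be in $\sT_{K'}$. Then each morphism $X'_k \to X_k$ factors through a constant object.
\end{itemize}
\end{Lemma}

\begin{proof}
We start with two observations.

(1) For $Z$ in $\sD$, each $K$-linear morphism $X \to Z \otimes K$ factors through some $S_K$ with $S$ in $\sT_{k_0}$. Indeed, a semifree resolution of $Z$ is a filtered union of finite semifree modules, and $X$ is perfect.

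(2) Each morphism $|X| \to S \otimes V$ is a $K$-linear morphism $X \to S \otimes K^n$ followed by $1 \otimes f$, for some $k_0$-linear map $f : K^n \to V$. Indeed, by adjunction it corresponds to a $K$-linear morphism from $X$ to $\Lin_{k_0}(K,S \otimes V)$. As each $\HH^i(S)$ is finite dimensional, this object is isomorphic to $S \otimes \Lin_{k_0}(K,V)$, a coproduct of copies of $S_K$. Now use that $X$ is compact.

(i) Put $R = K \otimes K$. The $R$-module
\[
  \Hom_{\sD}(S_K,Y) = \Lin_K(R,\Hom_{\sD}(S,|Y|))
\]
is injective. By (2), $\fd(X,Y)$ is a sum of quotients of such modules. It is therefore divisible, and so injective.

Next put $Q = \Lin_{k_0}(K,K) = \Lin_K(R,K)$. Since each $\HH^i(Y)$ is finite dimensional over $K$, we have $\Lin_{k_0}(K,Y) \cong Y \otimes_K Q$. Hence
\[
  \Hom_{\sD}(X,Y) = \Hom_K(X,Y \otimes_K Q) = \HH^0(\mathcal{H} \otimes^{\mathrm{L}}_R Q),
\]
where $\mathcal{H} = \RHom_K(X,|Y| \otimes K)$. Each cohomology module of $\mathcal{H}$ is finitely generated over $R$, as is seen by reducing to $X = B_0 \otimes K$. The universal coefficient sequence is
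\[
  0 \to \HH^0(\mathcal{H}) \otimes_R Q \to \Hom_{\sD}(X,Y) \to \Tor_1^R(\HH^1(\mathcal{H}),Q) \to 0.
\]
Its left term maps into $\fd(X,Y)$ by (1). Its right term has finite length, because for each maximal ideal $\mathfrak{n}$ we have
\[
  \Tor_1^R(R/\mathfrak{n},Q) \cong \Hom_R(R/\mathfrak{n},Q) = \Lin_K(R/\mathfrak{n},K).
\]

(ii) The summands of coproducts of copies of a compact object correspond to the projective modules over its endomorphism ring, which here is finite dimensional. So there are an indecomposable $S$ in $\sT_{k_0}$ and morphisms $S \to |X| \to S$ with composition $1$. Extend the first to $S_K \to X$ and factor the second as in (2). The composition $S_K \to X \to S_K^n$ has components $a_j \in \End(S) \otimes K$ with $\sum (1 \otimes f_j)(a_j) = 1$. Some $a_j$ lies outside $\rad \End(S) \otimes K$ and is thus invertible.

(iii) The map $K \otimes K' \to k$ is injective, hence flat. Therefore
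\[
  \Hom_k(X'_k,X_k) = \Hom_{K'}(X',|X| \otimes K') \otimes_{K \otimes K'} k,
\]
and (1) applies over $K'$.
\end{proof}

\begin{Construction}
\label{con:ring}
Let $K \subset k$ be a function field. Let $Z$ be a non-zero object of $\sT_K$ such that $Z_k$ is in $\sC$ and has no non-zero constant summand. Put
\[
  \Gamma = \End_{\sD}(Z)/\fd(Z,Z).
\]
By Lemma \ref{lem:constant}, this ring contains $K$ and is finite dimensional over $K$ on each side, so it is artinian. Note that $K$ need not be central. Let $\fr$ be the radical, and choose primitive idempotents $e_i$, one for each isomorphism class of simple modules.

Each division ring $L_i = e_i \Gamma e_i / e_i \fr e_i$ is a function field. To see this, note that $L_i$ acts $K$-linearly on $e_i\Gamma/e_i\fr$, so it embeds into a matrix ring over $K$. By Kaplansky's theorem it is finite dimensional over its centre, and the centre embeds into a finite extension of $K$. The centre is not $k_0$, since $e_i\Gamma/e_i\fr$ is finite dimensional over $L_i$ but not over $k_0$. So the centre is a function field, and it equals $L_i$ by Tsen's theorem. Since $\HH^2(L_i,-) = 0$, we can lift $L_i$ to a subfield of $e_i \Gamma e_i$, and we fix such a lifting.

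Let $E \subset k$ be a finite extension of $K$, and let $\sP$ be the exact category of $E$-$\Gamma$-bimodules which are finitely generated projective over $\Gamma$. In this category
\[
  \Ext^n(V,V') = \HH^n(E,\Hom_{\Gamma}(V,V')),
\]
so $\Ext^2$ vanishes. Put $W = E \otimes_K \Gamma$, and let $\sW$ be the closure of $W$ in $\sP$ under extensions and summands.

For $V$ in $\sP$, the quotient $\overline{V}_i = Ve_i/V\fr e_i$ is an $E \otimes L_i$-module of finite length. We choose $E$ so large that all composition factors of all $\overline{W}_i = E \otimes_K (\Gamma e_i/\fr e_i)$ are one-dimensional over $E$. They are then indexed by a finite set $P$ of pairs $p = (i,\sigma)$, where $\sigma : L_i \to E$ is an embedding. Let $O_p$ be the corresponding localization of $E \otimes L_i$, a discrete valuation ring with residue field $E$.

Writing $\fl$ for finite length modules, we obtain exact functors
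\begin{align*}
  \rho &: \sW \to \prod_{p \in P} \fl O_p, & \rho(V) &= (\overline{V}_i)_i, \\
  T_p &: \fl O_p \to \sP, & T_p(N) &= N \otimes_{L_i} e_i\Gamma.
\end{align*}
Finally, let $\sZ$ be the category of objects $X$ of $\sT_E$ such that $X_k$ is in $\sC$ and $|X|$ is a summand of some $|Z|^n$. Define
\[
  \Theta : \sZ \to \sP, \qquad \Theta X = \Hom_{\sD}(Z,X)/\fd(Z,X).
\]
\end{Construction}

\begin{Lemma}
\label{lem:Theta}
The functor $\Theta$ is full. It induces isomorphisms
\[
  \Pure(X,Y) \cong \Ext^1(\Theta X,\Theta Y)
\]
which are compatible with middle terms. Each object of $\sW$ is isomorphic to some $\Theta X$.
\end{Lemma}

\begin{proof}
We have $\Hom_{\Gamma}(\Theta X,\Theta Y) = \Hom_{\sD}(X,Y)/\fd(X,Y)$. By Lemma \ref{lem:constant}(i) over $E$, the bimodule $\fd(X,Y)$ has no higher Hochschild cohomology. So the first two claims follow from Lemma \ref{lem:pure}.

The essential image of $\Theta$ contains $W = \Theta(Z_E)$. It is closed under extensions because $\sZ$ is closed under pure extensions. It is closed under summands because idempotents lift along the surjection of finite dimensional algebras $\End_E(X) \to \End(\Theta X)$.
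\end{proof}

\begin{Lemma}
\label{lem:simples}
For $p$ in $P$ and $N$ in $\fl O_p$, the bimodule $T_p(N)$ is in $\sW$.
\end{Lemma}

\begin{proof}
We may assume that $N$ is simple. Put $T = T_p(N)$. The bimodule $T/T\fr$ is simple, and by the definition of $P$ it is both a quotient and a subobject of $W/W\fr$.

Let $\fm$ be the kernel of the multiplication $E \otimes K \to E$. If $M$ is a finite length $E \otimes K$-module killed by a power of $\fm$, then $M \otimes_K \Gamma$ is filtered by copies of $W$, so it is in $\sW$.

The generator $1 \otimes 1$ of $W$ is killed by $\fm$, so $T/T\fr$ has a non-zero element killed by $\fm$. Since $T$ has finite length over $E \otimes K$, this lifts to an element of $T$ killed by some $\fm^s$. By Nakayama's Lemma we obtain a surjection
\[
  W' = ((E \otimes K)/\fm^s) \otimes_K \Gamma \longrightarrow T.
\]

The duality $(-)^* = \Hom_{\Gamma}(-,\Gamma)$ takes $M \otimes_K \Gamma$ to $\Gamma \otimes_K \Lin_K(M,K)$. In particular $W^* \cong \Gamma \otimes_K E$. The simple bimodule $T^*/\fr T^*$ is a quotient of $W^*/\fr W^*$, so the preceding argument applies on the other side. Dualizing back gives an exact sequence $0 \to T \to W'' \to A \to 0$ in $\sP$ with $W''$ in $\sW$.

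Since $\Ext^2$ vanishes, this sequence is the pushout of a sequence $0 \to W' \to V \to A \to 0$ along $W' \to T$. Thus there is an exact sequence
\[
  0 \to W' \to T \oplus V \to W'' \to 0,
\]
and $T$ is in $\sW$.
\end{proof}

\begin{Lemma}
\label{lem:alternative}
At least one of the following holds.
\begin{itemize}
\item[(i)] There are $V$ and $V'$ in $\sW$ such that the classes in $\Ext^1(V,V')$ have infinitely many pairwise non-isomorphic middle terms.

\item[(ii)] The functor $\rho$ is an equivalence and is bijective on $\Ext^1$.
\end{itemize}
\end{Lemma}

\begin{proof}
For $p = (i,\sigma)$ and $q = (j,\sigma')$ in $P$, let $J_{qp}$ be the subfield of $E$ generated by $\sigma' L_j$ and $\sigma L_i$. It is a simple $L_j$-$L_i$-bimodule.

\emph{Case 1: No $J_{qp}$ is a composition factor of the corresponding $e_j \fr e_i$.}

Let $V$ and $V'$ be in $\sW$. The $E$-bimodule $\Hom_{\Gamma}(V,V'\fr)$ is filtered by the bimodules
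\[
  \Lin_{L_i}(\overline{V}_i,\overline{V'}_j \otimes_{L_j} M),
  \qquad M = e_j \fr^n e_i / e_j \fr^{n+1} e_i, \quad n \geq 1.
\]
The Hochschild cohomology of such a bimodule is
\[
  \Ext^*_{E \otimes L_i}(\overline{V}_i,\overline{V'}_j \otimes_{L_j} M).
\]
Suppose that the two modules had a point $\sigma$ of their supports in common. Then, for some $(j,\sigma')$ in $P$, a composition factor of $M$ would have a non-zero bimodule map to $E$, where $L_j$ acts through $\sigma'$ and $L_i$ through $\sigma$. That factor would be $J_{qp}$.

So the supports are disjoint and $\HH^*(E,\Hom_{\Gamma}(V,V'\fr)) = 0$. It follows that $\rho$ is bijective on $\Hom$ and $\Ext^1$. It is dense by Lemma \ref{lem:simples}, so (ii) holds.

\emph{Case 2: Some $J = J_{qp}$ is a composition factor of $e_j \fr e_i$.}

A finite length module over a commutative ring has each composition factor as a quotient. Hence there is a bimodule map $\pi : e_j \Gamma e_i \to J$ which is non-zero on $e_j \fr e_i$; if $i = j$, we take it to be zero on $L_i$. Let $n \geq 1$ be maximal with $\pi(e_j \fr^n e_i) \neq 0$.

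Let $O$ be the localization of $E \otimes J$ at the kernel of the multiplication to $E$. It is a discrete valuation ring dominating $O_p$ and $O_q$. For $N$ in $\fl O_p$ and $N'$ in $\fl O_q$, the map $\pi$ induces
\[
  \Hom_{\Gamma}(T_pN,T_qN') = \Lin_{L_i}(N,N' \otimes_{L_j} e_j \Gamma e_i)
  \to \Lin_J(N \otimes_{L_i} J,N' \otimes_{L_j} J).
\]
Applying $\HH^1(E,-)$ and localizing gives a natural map
\[
  \pi_* : \Ext^1(T_pN,T_qN') \to \Ext^1_O(N_O,N'_O).
\]
Since $\pi(e_j \fr^n e_i) = J$ and $\HH^2(E,-) = 0$, every class on the right is $\pi_*[\delta]$ for a derivation $\delta$ with values in $\Hom_{\Gamma}(T_pN,(T_qN')\fr^n)$.

By the \emph{pair} of an extension class we mean its middle term together with the distinguished submodule. By \cite[(0.1.3)]{RS}, there are infinitely many pairwise non-isomorphic indecomposable pairs $A' \subset A$ of $k_0[w]/(w^6)$-modules with $\dim A = 12$ and $\dim A' = 6$. We keep infinitely many for which the isomorphism types of $A'$ and $A/A'$ are fixed.

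Let $v$ be a uniformizer of $O$, let $r$ be the product of the ramification indices of $O$ over $O_p$ and $O_q$, and extend scalars along $k_0[w] \to O$, $w \mapsto v^r$. The pairs stay non-isomorphic by the Krull-Schmidt-Azumaya Theorem, since over $k_0[w]$ each becomes a direct sum of copies of itself. Their submodules and quotients are sums of modules $O/(v^{rs})$, so they have the form $N'_O$ and $N_O$. We have thus found $N$, $N'$, and infinitely many classes $\eta$ in $\Ext^1_O(N_O,N'_O)$ with non-isomorphic pairs.

Lift each $\eta$ to a derivation $\delta$ as above. The middle term $V_{\delta}$ of $[\delta]$ is the $\Gamma$-module $T_qN' \oplus T_pN$ on which $a \in E$ acts by $a + \delta(a)$. By Lemma \ref{lem:simples}, (i) will follow if these are pairwise non-isomorphic. An isomorphism $\varphi : V_{\delta} \to V_{\delta'}$ satisfies
\begin{equation}
\label{equ:iso}
  \varphi\,\delta(a) - \delta'(a)\,\varphi = a\varphi - \varphi a \qquad (a \in E).
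\end{equation}
In particular, $\varphi$ commutes with the untwisted action of $E$ modulo $\fr$.

Suppose $p \neq q$. Then $\varphi$ is congruent modulo $\fr$ to $T_q(\alpha') \oplus T_p(\alpha)$ for automorphisms $\alpha'$ of $N'$ and $\alpha$ of $N$. Take the component $T_pN \to T_qN'$ of \eqref{equ:iso} and apply $\pi$. The right side gives an inner derivation. Since $\pi$ kills $e_j \fr^{n+1} e_i$, the left side gives $\alpha'\eta - \eta'\alpha$. So the pairs of $\eta$ and $\eta'$ are isomorphic.

Suppose $p = q$. The same computation on all of $T_p(N' \oplus N)$ shows that $\eta$ and $\eta'$, extended by zero to self-extensions of $N'_O \oplus N_O$, are conjugate. Hence their pairs become isomorphic after adding the split pair $N_O \subset N_O \oplus N'_O$. This summand cancels by the Krull-Schmidt Theorem.

In either case $\eta = \eta'$, as required.
\end{proof}

\begin{Lemma}
\label{lem:finite}
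Suppose that each indecomposable of $\sC$ has essential dimension at most one. Then Lemma \ref{lem:alternative}(ii) holds.
\end{Lemma}

\begin{proof}
Otherwise Lemmas \ref{lem:Theta} and \ref{lem:alternative} give $X$ and $Y$ in $\sZ$ and infinitely many classes $\eta_s$ in $\Pure(X,Y)$ with pairwise non-isomorphic middle terms.

Let $\Omega$ be the algebraic closure of $E$ in $k$. Take an irreducible component of positive dimension of the Zariski closure of $\{\eta_s\}$ in $\Pure(X,Y) \otimes_E \Omega$, and let $R$ be its coordinate ring. Each non-empty open subset of $\Spec R$ contains infinitely many $\eta_s$. The tautological class gives a triangle
\[
  Y_R \to U \to X_R \to \Sigma Y_R
\]
in $\sT_R$. Embed $R$ into $k$ over $\Omega$, which is possible since the transcendence degree is infinite. Then $U_k$ is in $\sC$.

We claim that $U_k$ is defined over $\Omega$. If not, it has an indecomposable summand $U'$ which is not defined over $\Omega$. By hypothesis, $U'$ is defined over a function field, and this field is not contained in $\Omega$. By Lemma \ref{lem:constant}(iii), all morphisms from $U'$ to $X_k$ or $Y_k$ factor through constant objects.

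In particular, $U' \to U_k \to X_k$ factors through some $S_k \to X_k$, and the latter lifts to $U_k$ by \eqref{equ:pure}. So the inclusion $U' \to U_k$ is the sum of a morphism through $S_k$ and a morphism through $Y_k$. Hence it factors through a constant object. As the inclusion is split, $U'$ is constant, a contradiction.

Thus $U_k \cong U''_k$ for some $U''$ in $\sT_{\Omega}$. The isomorphism is defined over a finitely generated $R$-subalgebra $R'$ of $k$. The image of $\Spec R' \to \Spec R$ contains a non-empty open set, and at each $\Omega$-point of that set the fibre of $U$ is isomorphic to $U''$. This contradicts the choice of the $\eta_s$.
\end{proof}

\section{Main Theorem}
\label{sec:main}

Let $\partial$ be a derivation of a field $K \supset k_0$ and let $X$ be in $\sT_K$. Letting $a \in K$ act on $X \oplus X$ by $\left(\begin{smallmatrix} a & \partial a \\ 0 & a \end{smallmatrix}\right)$ gives a self-extension of $X$. Its connecting morphism is the \emph{Atiyah class}
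\[
  \at_{\partial}(X) : X \to \Sigma X.
\]
If $X$ is semifree, then up to sign this morphism is obtained by applying $\partial$ to the matrix of the differential of $X$; compare \cite[sec.\ 3]{BF}. Consequently, if $K \subset k$ and a derivation $\partial$ of $k$ restricts to $\sum c_s \partial_s$ with $c_s \in k$ and $\partial_s \in \Der(K)$, then
\begin{equation}
\label{equ:at}
  \at_{\partial}(X_k) = \sum \at_{\partial_s}(X) \otimes c_s.
\end{equation}

\begin{Theorem}
\label{thm:main}
In Setups \ref{set:blanket} and \ref{set:constants}, consider the following conditions.
\begin{itemize}
\item[(i)] Each indecomposable $X$ in $\sC$ has $\ed X \leq 1$.

\item[(ii)] Each non-constant indecomposable of $\sC$ lies in a homogeneous tube of $\sC$.

\item[(iii)] For each indecomposable $X$ in $\sC$ and each derivation $\partial$ of $k$ over $k_0$, the class $\at_{\partial}(X)$ is zero or almost split in $\sC$.
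\end{itemize}
Then (i) implies (ii). In characteristic zero, (i) is equivalent to (iii), and when these hold, the Auslander-Reiten triangle of each non-constant indecomposable is given by an Atiyah class.
\end{Theorem}

\begin{proof}
(i) $\Rightarrow$ (ii). Write a non-constant indecomposable of $\sC$ as $Z_k$, with $Z$ in $\sT_K$ for a function field $K$, and apply Construction \ref{con:ring}. By Lemma \ref{lem:finite}, $\rho$ is an equivalence which is bijective on $\Ext^1$. The object $W = \Theta(Z_E)$ is non-zero and has a local endomorphism ring, since $\Theta$ is full. So $P$ has a single element $p = (i,\sigma)$. Let $u$ be a uniformizer of $O_p$ and put $N_m = O_p/(u^m)$.

Fullness has the following consequence. Suppose that $X$ and $Y$ are indecomposable in $\sZ$, with $\Theta X$ and $\Theta Y$ non-zero. Then $h : Y \to X$ is invertible whenever $\Theta h$ is, as is seen by lifting the inverse.

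\emph{The objects of the tube.} By Lemma \ref{lem:Theta} there are indecomposables $X^{(m)}$ in $\sZ$ with $\rho\Theta X^{(m)} \cong N_m$. They are unique up to isomorphism, and one of them is $Z_E$. The local ring $\End_E(X^{(m)})$ maps onto $O_p/(u^m)$, so it has residue field $E$. Hence the $X^{(m)}_k$ are pairwise non-isomorphic indecomposables of $\sC$. They are non-constant because $\Theta X^{(m)} \neq 0$.

Recall that $\Ext^1_{O_p}(N_m,N_m) \cong N_m$, where a class of valuation $s$ has middle term $N_s \oplus N_{2m-s}$. The almost split classes are the non-zero elements of the socle. Let
\[
  X^{(m)} \to U \to X^{(m)} \xrightarrow{d} \Sigma X^{(m)}
\]
be the pure triangle corresponding to one of them. Then $d \neq 0$ and $d \circ \rad \End_E(X^{(m)}) = 0$. Moreover,
\[
  U \cong X^{(m-1)} \oplus X^{(m+1)} \oplus U' \quad \text{with } \Theta U' = 0.
\]
The identity of $|U'|$ lies in $\fd$, and $|U'|$ is a summand of $|X^{(m)} \oplus X^{(m)}|$. So $U' = 0$ by Lemma \ref{lem:constant}(ii).

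\emph{The triangles are Auslander-Reiten triangles.} Write $X = X^{(m)}$. By Remark \ref{rmk:AR}, it is enough to prove $d_k h = 0$ for each non-isomorphism $h : Y \to X_k$ with $Y$ indecomposable in $\sC$. This is known if $Y \cong X_k$, since $\rad \End_k(X_k) = \rad \End_E(X) \otimes_E k$. So assume $Y \not\cong X_k$.

If $Y$ is constant, then $d_k h = 0$ by \eqref{equ:pure}. Otherwise, by (i), $Y$ is defined over a function field $K' \subset k$. If $K'$ is not contained in the algebraic closure of $E$, then $d_k h = 0$ by Lemma \ref{lem:constant}(iii) and \eqref{equ:pure}.

In the remaining case we may assume $E \subset K'$. Write $Y = Y'_k$ with $Y'$ in $\sT_{K'}$. Apply Construction \ref{con:ring} again, now to $X_{K'} \oplus Y'$. This gives a field $E'$ and functors $\Theta'$ and $\rho'$, and Lemma \ref{lem:finite} applies to $\rho'$. The modules
\[
  N = \rho'\Theta'(X_{E'}), \qquad N' = \rho'\Theta'(Y'_{E'})
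\]
are indecomposable and non-isomorphic, by Lemma \ref{lem:constant}(ii) and fullness.

The morphism $d_{E'}$ is pure, non-zero, and killed by the radical of $\End_{E'}(X_{E'})$. So it corresponds to an almost split class in $\Ext^1(N,N)$, and the pullback of this class along any map $N' \to N$ is zero. Lemma \ref{lem:Theta} now gives $d_{E'} \circ \Hom_{E'}(Y'_{E'},X_{E'}) = 0$. Extending scalars to $k$ gives $d_k h = 0$.

For the rest of the proof, the characteristic is zero.

(i) $\Rightarrow$ (iii). Constant objects have zero Atiyah classes. So keep the notation $X = X^{(m)}$, and let $\partial$ be a non-zero derivation of $E$. The class $\at_{\partial}(X)$ is pure. It corresponds to the self-extension $N_m \oplus N_m$ on which $L_i$ acts diagonally and $a \in E$ acts by $\left(\begin{smallmatrix} a & \partial a \\ 0 & a \end{smallmatrix}\right)$.

Choose $t$ in $L_i \setminus k_0$. As $L_i$ and $E$ are separable over $k_0(t)$ and $k_0(\sigma t)$, we can take $u = 1 \otimes t - \sigma t \otimes 1$, and $c = -\partial(\sigma t)$ is non-zero. Then $u^s$ acts on the extension by
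\[
  \begin{pmatrix} u & c \\ 0 & u \end{pmatrix}^{\!s}
  = \begin{pmatrix} u^s & scu^{s-1} \\ 0 & u^s \end{pmatrix}.
\]
This is non-zero for $s = m$ and zero for $s = m+1$. So the class has valuation $m-1$, and $\at_{\partial}(X)$ is a non-zero scalar multiple of $d$.

Since $\Der(E,k) = k\partial$, equation \eqref{equ:at} proves (iii). Since $\partial$ extends to $k$, it also proves the last claim of the theorem.

(iii) $\Rightarrow$ (i). Suppose that an indecomposable of $\sC$ has essential dimension $t \geq 2$. Write it as $X_k$, with $X$ in $\sT_K$ and $K$ finitely generated of transcendence degree $t$.

Any two almost split morphisms $d,d' : X_k \to \Sigma X_k$ are proportional. Indeed, $d = \Sigma(g)d'$ by Remark \ref{rmk:AR}, and $g$ is a scalar plus a non-section. All derivations of $K$ extend to $k$, so by (iii) and \eqref{equ:at} the $K$-linear map $\Der(K) \to \Hom_K(X,\Sigma X)$ has rank at most one. Hence $\at_{\partial}(X) = 0$ for some $\partial \neq 0$.

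Take $X$ semifree. The extension defining $\at_{\partial}(X)$ then splits, which gives a $B_0$-linear chain map $\nabla : X \to X$ with $\nabla(ax) = a\nabla(x) + \partial(a)x$. Consider the ring homomorphism
\[
  \gamma = \exp(\varepsilon\partial) : K \to K[[\varepsilon]].
\]
Let $X^{\gamma}$ and $X'$ be the base changes of $X$ to $K[[\varepsilon]]$ along $\gamma$ and along the inclusion. For each $n$, the operator $\exp(\varepsilon\nabla)$ is an isomorphism $X^{\gamma}/\varepsilon^n \to X'/\varepsilon^n$ lifting the identity of $X$.

The obstruction to lifting the identity to a morphism $X^{\gamma} \to X'$ lies in the finitely generated $K[[\varepsilon]]$-module $\Hom(X^{\gamma},\Sigma X')$. It is divisible by $\varepsilon^{n-1}$ for each $n$, so it is zero. The cone of a lifting has finitely generated cohomology modules on which $\varepsilon$ is bijective, so the cone is zero. Thus $X^{\gamma} \cong X'$.

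Write $X = F_K$, where $F$ is in $\sT_R$ for a finitely generated $k_0$-algebra $R$ with fraction field $K$. Choose $g$ in $R$ with $\partial g \neq 0$, and let $\Omega$ be the algebraic closure of $K$ in $k$. There is a finitely generated $\Omega$-subalgebra $R'$ of $\Omega((\varepsilon))$ which contains $\gamma(R)$ and satisfies
\[
  F \otimes^{\mathrm{L}}_{R,\gamma} R' \cong X \otimes_K R'.
\]
The function $\gamma(g)$ on $\Spec R'$ is non-constant, so it omits only finitely many values. In particular, it takes a value $c \in k_0$ at some $\Omega$-point. Specializing at that point shows that $X_{\Omega}$ is the base change of $F$ along a homomorphism $R \to \Omega$ which kills $g - c \neq 0$. So $\ed X_k < t$, a contradiction.
\end{proof}

\section{Existence of homogeneous tubes in tame subcategories}
\label{sec:tame}

We return to Setup \ref{set:blanket}. Theorem \ref{thm:main} will be used in two ways: with a small field of constants, and with $k$ itself as the field of constants.

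\begin{Theorem}
\label{thm:countable}
Suppose that $k$ is uncountable and that $\sC$ is tame. Then, up to isomorphism, all but countably many indecomposables $X$ of $\sC$ lie in homogeneous tubes of $\sC$.

If such an $X$ has an Auslander-Reiten translate $\tau X$ in $\sT$, then $\tau X$ has a $\sC$-cover of the form $X \to \tau X$.
\end{Theorem}

\begin{proof}
Replace $B$ by a quasi-isomorphic dg subalgebra of countable dimension. The category $\sT$ is a countable union of bounded classes. So there are countably many one-parameter families $(R,F)$ such that each indecomposable of $\sC$ is a summand of a fibre of one of them.

Choose a countable algebraically closed field $k_0 \subset k$ over which $B$ and all these families are defined. A fibre then comes from a homomorphism $R_0 \to k$, where $R_0$ is a finitely generated $k_0$-algebra of dimension at most one. Its summands are defined over the algebraic closure of the fraction field of the image, so they have essential dimension at most one.

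Theorem \ref{thm:main} applies, and $\sT_{k_0}$ has only countably many isomorphism classes. The last claim follows from the implication (ii) $\Rightarrow$ (i) of \cite[thm.\ 3.1]{J}, which exhibits the first term of the triangle in $\sC$ as a $\sC$-cover of $\tau X$.
\end{proof}

\begin{Theorem}
\label{thm:finite}
Suppose that $\sC$ is tame, with $k$ of any cardinality. Let
\[
  A_j \to U_j \to X_j \to \Sigma A_j \qquad (j \in \mathbb{N})
\]
be Auslander-Reiten triangles in $\sC$, where the $X_j$ are pairwise non-isomorphic and the $A_j$ and $X_j$ form a bounded class. Then for all but finitely many $j$, we have $A_j \cong X_j$ and $U_j$ has at most two indecomposable summands.
\end{Theorem}

\begin{proof}
Otherwise we may assume that the conclusion fails for every $j$. Let $\mathcal{U}$ be a non-principal ultrafilter on $\mathbb{N}$; in this proof, ``almost all'' refers to $\mathcal{U}$.

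The ultrapower $k^{\mathcal{U}}$ is algebraically closed. It has infinite transcendence degree over $k$: if $k_1 \subset k$ is a countably infinite subfield, then $k_1^{\mathcal{U}}$ is uncountable and linearly disjoint from $k$ over $k_1$. We use $k \subset k^{\mathcal{U}}$ as the pair of fields in Setup \ref{set:constants}.

Let $\sT^{\mathcal{U}}$ be the triangulated category whose objects are sequences in $\sT$ and whose morphism spaces are ultraproducts. The field $k^{\mathcal{U}}$ is the filtered colimit of the rings $k^I$ for $I \in \mathcal{U}$. So taking components defines a triangulated functor
\[
  \per(B \otimes_k k^{\mathcal{U}}) \to \sT^{\mathcal{U}}.
\]
It is fully faithful, because $\HH^i(B) \otimes_k k^{\mathcal{U}} = \HH^i(B)^{\mathcal{U}}$ for each $i$. Its essential image is therefore the thick subcategory generated by $B$. Up to isomorphism, this consists of the bounded sequences.

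Let $\sC'$ consist of the bounded sequences with almost all components in $\sC$. It is closed under extensions and summands. If $Y$ is indecomposable in $\sC'$, then almost all $Y_j$ are indecomposable. By tameness they are summands of fibres of a one-parameter family $(R,F)$. The corresponding points combine to a homomorphism $R \to k^{\mathcal{U}}$, and $Y$ is a summand of $F \otimes^{\mathrm{L}}_R k^{\mathcal{U}}$. Hence $\ed Y \leq 1$, and Theorem \ref{thm:main} applies to $\sC'$.

The given triangles define a triangle $A \to U \to X \to \Sigma A$ in $\sC'$. A morphism of sequences is zero, a section, or a retraction precisely when almost all of its components are. So this is an Auslander-Reiten triangle in $\sC'$. The object $X$ is non-constant, since the $X_j$ are pairwise non-isomorphic.

By Theorem \ref{thm:main} and uniqueness, $A \cong X$ and $U$ has at most two indecomposable summands. The same then holds for almost all components, a contradiction.
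\end{proof}

\begin{Corollary}
Suppose that $\sT$ is tame and has a Serre functor $\nu$. In each bounded class, all but finitely many isomorphism classes of indecomposables satisfy $\nu X \cong \Sigma X$.
\end{Corollary}

\begin{proof}
By \cite{RVdB}, $\sT$ has Auslander-Reiten triangles with translation $\Sigma^{-1}\nu$. This is a triangulated functor, so it preserves bounded classes. Apply Theorem \ref{thm:finite}.
\end{proof}

Finally, let $\Lambda$ be any finite dimensional $k$-algebra and let $\sC \subset \md \Lambda$ be closed under extensions and summands. Call $\sC$ \emph{tame as a category of modules} if for each $n$, its indecomposables of dimension $n$ occur among the fibres of a $\Lambda \otimes_k R$-module $M$ which is finitely generated projective over $R$. Here $R$ is as in Definition \ref{def:tame}. For $\sC = \md \Lambda$ this holds whenever $\Lambda$ is tame.

Put $S = \Lambda/\rad \Lambda$ and $B = \RHom_{\Lambda}(S,S)$. Then $\sD^{\mathrm{b}}(\md \Lambda) \simeq \per B$, so Setup \ref{set:blanket} applies. Auslander-Reiten triangles in $\sC$ are the same as Auslander-Reiten sequences in $\sC$. A class of modules is bounded precisely when its dimensions are bounded.

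Given $M$ as above, we may assume that $R$ is reduced. After treating finitely many points as separate components, we may also assume that the layers of the $\rad \Lambda$-adic filtration of $M$ are projective over $R$. Then $M$ lies in the thick subcategory generated by $S \otimes_k R$. This subcategory is equivalent to $\per(B \otimes_k R)$, compatibly with taking fibres. So $\sC$ is tame in the sense of Definition \ref{def:tame}.

\begin{Corollary}
\label{cor:modules}
Let $\sC \subset \md \Lambda$ be closed under extensions and summands, and tame as a category of modules.
\begin{itemize}
\item[(i)] If $k$ is uncountable, then all but countably many indecomposables of $\sC$ lie in homogeneous tubes of $\sC$.

\item[(ii)] Suppose that $\sC$ is a torsion class, or is contravariantly finite and resolving. Then in each dimension, all but finitely many indecomposables $X$ of $\sC$ have an Auslander-Reiten sequence
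\[
  0 \to X \to U \to X \to 0
\]
in $\sC$.
\end{itemize}
\end{Corollary}

\begin{proof}
Part (i) is Theorem \ref{thm:countable}.

For (ii), note that Ext-projective objects of $\sC$ have no self-extensions. They therefore have open orbits in the module varieties, so there are only finitely many in each dimension. By \cite{Kleiner}, every other indecomposable $X$ ends an Auslander-Reiten sequence in $\sC$ whose first term is a summand of the $\sC$-cover of $\tau_{\Lambda} X$.

We have $\dim \tau_{\Lambda} X \leq (\dim \Lambda)^2 \dim X$. For a torsion class, the cover is a submodule of $\tau_{\Lambda} X$. For a resolving subcategory, each module has a precover filtered by the covers of its composition factors; see \cite[props.\ 3.6 and 3.7]{AR}. In both cases, bounding $\dim X$ bounds the dimension of the first term, so Theorem \ref{thm:finite} applies.
\end{proof}

Part (ii) applies, for instance, to the Gorenstein projective modules over an Iwanaga-Gorenstein algebra, and to the modules with a standard filtration over a standardly stratified algebra, whenever these form a tame category. The case $\sC = \md \Lambda$ recovers \cite[thm.\ D]{CB1}.

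\begin{thebibliography}{99}

\bibitem{AR} M.~Auslander and I.~Reiten, \emph{Applications of contravariantly finite subcategories}, Adv.\ Math.\ \textbf{86} (1991), 111--152.

\bibitem{AS} M.~Auslander and S.~O.~Smal\o, \emph{Almost split sequences in subcategories}, J.~Algebra \textbf{69} (1981), 426--454.

\bibitem{Bautista} R.~Bautista, \emph{On derived tame algebras}, Bol.\ Soc.\ Mat.\ Mexicana (3) \textbf{13} (2007), 25--54.

\bibitem{BR} D.~Benson and Z.~Reichstein, \emph{Fields of definition for representations of associative algebras}, arXiv:1702.06447.

\bibitem{BF} R.-O.~Buchweitz and H.~Flenner, \emph{A semiregularity map for modules and applications to deformations}, Compositio Math.\ \textbf{137} (2003), 135--210.

\bibitem{CCWX} L.~Chen, Z.~Chen, Y.~Wen, and W.~Xia, \emph{Auslander-Reiten translation and the representation dimension of tame algebras}, arXiv:2611.41684.

\bibitem{CB1} W.~Crawley-Boevey, \emph{On tame algebras and bocses}, Proc.\ London Math.\ Soc.\ (3) \textbf{56} (1988), 451--483.

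\bibitem{CB2} W.~Crawley-Boevey, \emph{Tame algebras and generic modules}, Proc.\ London Math.\ Soc.\ (3) \textbf{63} (1991), 241--265.

\bibitem{J} P.~J\o rgensen, \emph{Auslander-Reiten triangles in subcategories}, J.~K-Theory \textbf{3} (2009), 583--601. Numbering follows the arXiv version of June 2006.

\bibitem{Keller} B.~Keller, \emph{Deriving DG categories}, Ann.\ Sci.\ \'Ecole Norm.\ Sup.\ (4) \textbf{27} (1994), 63--102.

\bibitem{Kleiner} M.~Kleiner, \emph{Approximations and almost split sequences in homologically finite subcategories}, J.~Algebra \textbf{198} (1997), 135--163.

\bibitem{RVdB} I.~Reiten and M.~Van den Bergh, \emph{Noetherian hereditary abelian categories satisfying Serre duality}, J.~Amer.\ Math.\ Soc.\ \textbf{15} (2002), 295--366.

\bibitem{RS} C.~M.~Ringel and M.~Schmidmeier, \emph{Invariant subspaces of nilpotent linear operators, I}, J.~Reine Angew.\ Math.\ \textbf{614} (2008), 1--52.

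\bibitem{Scavia} F.~Scavia, \emph{Essential dimension of representations of algebras}, arXiv:1804.00642.

\bibitem{TV} B.~To\"en and M.~Vaqui\'e, \emph{Moduli of objects in dg-categories}, Ann.\ Sci.\ \'Ecole Norm.\ Sup.\ (4) \textbf{40} (2007), 387--444.

\end{thebibliography}

\end{document}
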